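# Dvoretzky's theorem for subspaces of $L_p$ beyond Haar-random sections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Paouris and Valettas proved that every $n$-dimensional subspace of $L_p$, $2<p<\infty$, has a $(1+\varepsilon)$-Euclidean subspace of dimension $c_p\min\{\varepsilon^2n,(\varepsilon n)^{2/p}\}$. We improve this for every $p$. For even $p$ we remove the term $\varepsilon^2n$, and we find exactly Euclidean subspaces of polynomial dimension. For $p=4$ their dimension is of order $n^{1/3}$, which is optimal. For all other $p$ we improve the term $\varepsilon^2n$ by an unbounded factor, and we prove lower bounds showing that little more is possible.

## 1. Results

Scalars are real, $p>2$ and $k\ge2$. Let $N_p(k,\varepsilon)$ be the least $n$ such that every $n$-dimensional subspace of $L_p$ contains a subspace $(1+\varepsilon)$-isomorphic to $\ell_2^k$. Apart from the isometric case $\varepsilon=0$, we assume $0<\varepsilon\le1/2$. The letters $C,c$ denote positive absolute constants. Constants implicit in $\lesssim$ and $\asymp$ depend only on $p$, unless indicated otherwise.

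### Previous results

Improving on Figiel, Lindenstrauss and Milman [FLM], Paouris and Valettas [PV] proved
$$N_p(k,\varepsilon)\lesssim \frac{k^{p/2}}{\varepsilon}+\frac{k}{\varepsilon^2}.\tag{1}$$
This is optimal for Haar-random subspaces of $\ell_p^n$ [PVZ], and it gives only bounded dimension when $\varepsilon\le n^{-1/2}$. I know of three other results that apply to all subspaces of $L_p$ and compete with (1).

* Klartag and Moshe [KM] recently proved the bound $(C/\varepsilon)^{(k+1)/2}\log(1/\varepsilon)$ for all normed spaces. For fixed $p$ and $k\ge3$, it does not improve (1).
* For $k=2$, an argument of Gromov gives $C\varepsilon^{-1/2}$; see [Mi].
* Dol'nikov and Karasev [DK] proved the Gromov–Milman conjecture on polynomials, which implies $N_p(k,0)<\infty$ for even $p$. To my knowledge no polynomial bound was known, even for $p=4$.

### New results

Let $S=S^{k-1}$, let $\sigma$ be its uniform probability measure, and put
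$$\lambda=\int_S|\theta_1|^p\,d\sigma\asymp k^{-p/2}.$$

**Theorem 1.** *If $p\ge4$ is an even integer, then*
$$N_p(k,\varepsilon)\le \frac{Cp^3\log p}{\lambda\,\varepsilon}\lesssim\frac{k^{p/2}}{\varepsilon}.$$
*Thus every $n$-dimensional subspace of $L_p$ has a $(1+\varepsilon)$-Euclidean subspace of dimension at least $c(\varepsilon n)^{2/p}$. If $\varepsilon n\ge C^p$, the dimension is at least $cp(\varepsilon n)^{2/p}$.*

**Theorem 2.** *Suppose that $p$ is not an even integer.*

*(a) With $D=2+\log(1/\varepsilon)/\log k$,*
$$N_p(k,\varepsilon)\lesssim\frac{k^{p/2}}{\varepsilon}+\frac{k}{\varepsilon^2}\cdot\frac{\log D}{D^{p-1/2}}.$$

*(b) For every fixed $k$,*
$$N_p(k,\varepsilon)\lesssim_{p,k}\varepsilon^{-\max\left\{1,\ \frac{2(k+1)}{k+2p}\right\}}\log^2(1/\varepsilon).$$

The exponent in (b) is less than $2$ for every $k$. At $\varepsilon=n^{-1/2}$, where (1) gives bounded dimension, we obtain dimension $cn^{1/p}$ for even $p$. For the other $p$ we obtain $c_p(\log n)^{p-1/2}/(\log\log n)^{p+1/2}$.

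**Theorem 3.** *If $p\ge4$ is an even integer, then*
$$k^{p-1}/p!\le N_p(k,0)\lesssim k^{(p-1)!!}.$$
*In particular $N_4(k,0)\asymp k^3$. Explicitly, $N_4(k,0)\le 2k+\binom{2k+1}{3}$.*

For $p=4$, Theorems 1 and 3 replace the dimension $\min\{\varepsilon^2n,\sqrt{\varepsilon n}\}$ of [PV] by $\max\{n^{1/3},\sqrt{\varepsilon n}\}$.

The last theorem shows that the distinction between even and other exponents is necessary.

**Theorem 4.** *Suppose that $p$ is not an even integer and that $\ell_2^k$ is $(1+\varepsilon)$-isomorphic to a subspace of $\ell_p^n$. Put $L=\log(1/\varepsilon)$.*

*(a) We have $n\gtrsim_{p,k}\varepsilon^{-2(k-1)/(k+2p)}$.*

*(b) If $k\ge C_pL$, then*
$$n\gtrsim \frac{k^{p/2}}{\varepsilon L^{3p/2}}+\frac{k}{\varepsilon^2L^{2p+3}}.$$

So for these $p$, and $k\ge C_p\log(1/\varepsilon)$, at most a power of $\log(1/\varepsilon)$ can be gained in (1). Part (a) is essentially known ([BLM] for $p=1$; see also [LLW, L1]) and is included for comparison with Theorem 2(b). Li [L2] proved a lower bound of order $k/\varepsilon^2$, up to logarithms, for embedding a worst-case $k$-dimensional subspace of $L_p$. Part (b) concerns $\ell_2^k$ itself.

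For even $p$, I do not determine the optimal dependence on $\varepsilon$, nor the exponent in Theorem 3 when $p\ge6$.

### Method

From [KM] I take the idea of drawing the embedding from a log-concave measure adapted to the space, and averaging over rotations of $\mathbb R^k$. The new ingredient is a penalty on the non-Euclidean part of the induced norm, chosen so that log-concavity survives. Proposition 5(i) below is modelled on the Gaussian domination of Fröhlich, Simon and Spencer [FSS]. Part (ii) follows Maurey's way of deriving concentration from the Prékopa–Leindler inequality [Ma]. Theorem 3 has a separate variational proof.

We use the following standard facts.

**Prékopa's theorem and the Prékopa–Leindler inequality** [Pr]. Marginals of log-concave functions are log-concave. If nonnegative measurable functions satisfy $h(\frac1J\sum x_j)\ge\prod g_j(x_j)^{1/J}$ for all $x_1,\dots,x_J$, then $\int h\ge\prod(\int g_j)^{1/J}$.

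**Banach's theorem** [Ba]. Let $Q$ be a form (a homogeneous polynomial) of degree $d$ on $\mathbb R^k$. Its symmetric $d$-linear form has norm $\|Q\|_\infty=\max_S|Q|$. Hence, on the unit ball and for $u\in S$,
$$|\partial_uQ|\le d\|Q\|_\infty,\qquad|\partial_u^2Q|\le d(d-1)\|Q\|_\infty.\tag{2}$$

**Nets.** Call a random variable $Y$ *$s$-subgaussian* if $\mathbb Ee^{tY}\le e^{s^2t^2/2}$ for all real $t$. By (2), $\|Q\|_\infty$ is at most twice the maximum of $|Q|$ on a $1/(2d)$-net of $S$. There is such a net with at most $(5d)^k$ points. So if $Q$ is a random form of degree $d\ge2$ whose values on $S$ are $s$-subgaussian, then
$$\|Q\|_\infty\le Cs\sqrt{k\log d}\quad\text{with probability at least }9/10.\tag{3}$$
For even $d$, this covers even polynomials of degree at most $d$, since they agree on $S$ with forms of degree $d$. Using a product of nets, it also covers functions on $S\times S$ that are such polynomials in each variable.

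## 2. A penalized random embedding

Let $X\subset L_p(\Omega,\mu)$ have dimension $n$, with $nk\ge p$. Regard $f\in X^k$ as a function $\Omega\to\mathbb R^k$. It defines an operator $T_f:\mathbb R^k\to X$ by $T_fx=\langle f,x\rangle$. For a continuous $p$-homogeneous function $\phi$ on $\mathbb R^k$, write
$$f[\phi]=\int_\Omega\phi(f(\omega))\,d\mu(\omega).$$
For $x\in S$ put
$$\rho(y)=|y|^p,\qquad e_x(y)=|\langle x,y\rangle|^p,\qquad a_x=e_x-\lambda\rho .$$
Then $\|T_fx\|^p=\lambda f[\rho]+f[a_x]$. Therefore $T_f$ has distortion at most $1+\varepsilon$ whenever $f\neq0$ and
$$\sup_{x\in S}|f[a_x]|\le\tfrac{\varepsilon}{2}\,\lambda f[\rho].\tag{4}$$

Let $\mathcal F$ be the space of even, $p$-homogeneous $C^2$ functions on $\mathbb R^k$ with mean zero on $S$. Put
$$\|\phi\|_*=\sup_{y,u\in S}|\partial_u^2\phi(y)|.$$
Euler's identity gives $|\phi|\le\frac12\|\phi\|_*$ and $|\nabla\phi|\le\|\phi\|_*$ on $S$. In particular $\|\cdot\|_*$ is a norm. Since $\nabla^2\rho(y)\succeq p|y|^{p-2}I$, the functions
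$$\tfrac12\|\phi\|_*\,\rho\pm\phi\quad\text{are convex.}\tag{5}$$

Let $H\subset\mathcal F$ be a finite-dimensional $O(k)$-invariant subspace, equipped with an $O(k)$-invariant inner product. Define $\Phi(f)\in H$ by $\langle\Phi(f),\phi\rangle_H=f[\phi]$ for all $\phi\in H$. Set
$$K=\{\phi\in H:\|\phi\|_*\le1\},\qquad \Lambda(u)=\max_{\phi\in K}\Big(\langle u,\phi\rangle_H-\tfrac12\|\phi\|_H^2\Big),$$
$$W(f)=f[\rho]+\Lambda(\Phi(f)).$$
Since $0\in K$ and $|\phi|\le\rho/2$ for $\phi\in K$, we have
$$f[\rho]\le W(f)\le\tfrac32f[\rho].\tag{6}$$
Let $\Psi(f)$ be the point of $K$ nearest to $\Phi(f)$ in $H$. A nearest point that lies in the interior of $K$ is the point itself, so
$$\|\Psi(f)\|_*<1\quad\Longrightarrow\quad\Phi(f)=\Psi(f).\tag{7}$$
Below, $\|\cdot\|_2$ is the norm of $L_2(\sigma)$ and $\nabla$ is the full gradient in $\mathbb R^k$.

**Proposition 5.** *Let $f\in X^k$ be random, with density proportional to $e^{-W}$.*

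1. *For every $h\in H$, $\ \mathbb E\exp\langle\Psi(f),h\rangle_H\le\exp(\|h\|_H^2/2)$.*
2. *For every $b\in\mathcal F$ with $\|b\|_*\le1/2$, $\ \mathbb E\exp f[b]\le\exp(2nk\|\nabla b\|_2^2)$.*
3. *With probability at least $6/7$, $\ f[\rho]\ge nk/(29p)$.*

We refer to these statements as (i), (ii) and (iii). The gain over Haar-random subspaces comes from (i), whose right side does not depend on $n$.

*Proof of (i).* By (5), the function
$$f[\rho]+\Lambda(\Phi(f)-h)=\max_{\phi\in K}\Big(f[\rho+\phi]-\langle h,\phi\rangle_H-\tfrac12\|\phi\|_H^2\Big)$$
is jointly convex in $(f,h)$. By Prékopa's theorem,
$$I(h)=\int_{X^k}e^{-f[\rho]-\Lambda(\Phi(f)-h)}\,df$$
is log-concave. It is positive, and it is finite because $\Lambda\ge0$.

For $U\in O(k)$, the map $f\mapsto Uf$ preserves volume and $f[\rho]$, and $\Phi(Uf)=\Phi(f)\circ U^{-1}$. Hence $W$ and $I$ are $O(k)$-invariant. The Haar average of $h\circ U$ is zero, because $h$ has mean zero on $S$. Concavity of $\log I$ therefore gives $I(h)\le I(0)$.

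If $\psi$ is the point of $K$ nearest to $u$, then for all $\phi\in K$,
$$\langle u,\phi\rangle_H-\tfrac12\|\phi\|_H^2\le\Lambda(u)-\tfrac12\|\phi-\psi\|_H^2 .$$
Subtracting $\langle h,\phi\rangle_H$ and maximizing over $\phi$ gives
$$\Lambda(u-h)\le\Lambda(u)-\langle\psi,h\rangle_H+\tfrac12\|h\|_H^2.$$
Thus $1\ge I(h)/I(0)\ge\mathbb E\exp\big(\langle\Psi(f),h\rangle_H-\frac12\|h\|_H^2\big)$.

*Proof of (ii).* Put $\Delta(z,y)=\rho(z)-\rho(y)-\langle\nabla\rho(y),z-y\rangle$. Convexity of $t\mapsto t^{p/2}$ gives $\Delta(z,y)\ge|y|^{p-2}|z-y|^2$. By (5), $\rho/4-b$ is convex. Hence
$$b(z)\le b(y)+\langle\nabla b(y),z-y\rangle+\tfrac14\Delta(z,y)\le\tilde b(y)+\tfrac12\Delta(z,y),\tag{8}$$
where $\tilde b(y)=b(y)+|y|^{2-p}|\nabla b(y)|^2$ and $\tilde b(0)=0$.

The function $\tilde b$ is continuous and $p$-homogeneous. Its mean on $S$ is $\|\nabla b\|_2^2\le1/4$. Fix $\delta$ with $\|\nabla b\|_2^2<\delta\le1/2$. Approximating Haar measure, choose $U_1,\dots,U_J\in O(k)$ with $\frac1J\sum_j\tilde b\circ U_j\le\delta\rho$.

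Let $f^1,\dots,f^J\in X^k$ have average $f$, and put
$$R=\frac1J\sum_j\int\Delta(f^j,f)\,d\mu=\frac1J\sum_jf^j[\rho]-f[\rho].$$
By (5), the function $W(f)-\frac12f[\rho]$ is convex, so $\frac1J\sum_jW(f^j)\ge W(f)+R/2$. By (8) and the rotation invariance of $\Delta$, we have $\frac1J\sum_jf^j[b\circ U_j]\le\delta f[\rho]+R/2$. Subtract these inequalities. Using (6), the convexity of $W$ and $W(0)=0$, we get
$$\frac1J\sum_j\big(W(f^j)-f^j[b\circ U_j]\big)\ge(1-\delta)W(f)\ge W((1-\delta)f).$$
By invariance, each integral $\int e^{-W(f)+f[b\circ U_j]}\,df$ equals $I(0)\,\mathbb Ee^{f[b]}$. The Prékopa–Leindler inequality now gives
$$\mathbb Ee^{f[b]}\le(1-\delta)^{-nk}\le e^{2nk\delta}.$$
Let $\delta$ decrease to $\|\nabla b\|_2^2$.

*Proof of (iii).* By (6) and homogeneity,
$$\mathbb Ee^{-29f[\rho]}\le\frac{\int e^{-30f[\rho]}\,df}{\int e^{-3f[\rho]/2}\,df}=20^{-nk/p}.$$
By Markov's inequality, the exceptional probability is at most $(e/20)^{nk/p}\le1/7$. ∎

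## 3. Even exponents: proof of Theorem 1

Give the forms of degree $p$ the Hilbert–Schmidt inner product of their symmetric tensors. Then $\langle\phi,e_x\rangle_{HS}=\phi(x)$ and $\|e_x\|_{HS}=1$ for $x\in S$.

Let $H$ consist of the forms with mean zero on $S$. Since $\lambda\rho=\int e_x\,d\sigma(x)$, the form $\rho$ is orthogonal to $H$. So $a_x$ is the orthogonal projection of $e_x$ onto $H$. In particular $\|a_x\|_{HS}\le1$, and $\langle\phi,a_x\rangle_{HS}=\phi(x)$ for $\phi\in H$.

Apply Proposition 5 with $\|\cdot\|_H=A\|\cdot\|_{HS}$, where $A$ will be chosen shortly. Write $\Psi=\Psi(f)$. By (i), $\Psi(x)=A^{-2}\langle\Psi,a_x\rangle_H$ is $A^{-1}$-subgaussian. By (3), with probability at least $9/10$,
$$\|\Psi\|_\infty\le t/A,\qquad\text{where }t=C\sqrt{k\log p}.$$
Choose $A=p^2t$. On this event (2) gives $\|\Psi\|_*<1$, so $\Phi(f)=\Psi$ by (7). Therefore, for every $x\in S$,
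$$|f[a_x]|=A^2|\Psi(x)|\le At\le Cp^2k\log p .$$
With positive probability we also have $f[\rho]\ge nk/(29p)$. Then (4) holds as soon as $n\ge Cp^3\log p/(\lambda\varepsilon)$. This proves the first assertion.

For the remaining assertions, note that
$$\frac1\lambda=\frac{k(k+2)\cdots(k+p-2)}{(p-1)!!}\le\big(e(1+k/p)\big)^{p/2},$$
and that $(Cp^3\log p)^{2/p}$ is bounded. So the embedding exists whenever $1+k/p\le c(\varepsilon n)^{2/p}$. This gives dimension $cp(\varepsilon n)^{2/p}$ when $\varepsilon n\ge C^p$. Otherwise $(\varepsilon n)^{2/p}\le C^2$, and a line suffices. ∎

## 4. Other exponents: proof of Theorem 2

### Spherical harmonics

All degrees $j$ below are even. Let $d_j$ be the dimension of the space of spherical harmonics of degree $j$, and let $Z_j(x,y)$ be its reproducing kernel in $L_2(\sigma)$. Then $\|Z_j(x,\cdot)\|_2^2=Z_j(x,x)=d_j$, and
$$\tbinom{j+k-2}{j}\le d_j\le2\tbinom{j+k-2}{j}.$$
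Write $(a)_m=a(a+1)\cdots(a+m-1)$. The classical Funk–Hecke expansion of $|t|^p$ is
$$e_x|_S=\sum_j\lambda_jZ_j(x,\cdot),\qquad\lambda_{2m}=(-1)^m\lambda\,\frac{(-p/2)_m}{((k+p)/2)_m}.$$
No $\lambda_j$ vanishes, since $p$ is not even. For $j=2m\ge2$,
$$\binom{j+k-2}{j}\frac{\lambda_j^2}{\lambda^2}=\frac{(-p/2)_m^2}{(1/2)_m(1)_m}\cdot\frac{((k-1)/2)_m\,(k/2)_m}{((k+p)/2)_m^2}.$$
Recall that $\Gamma(a+r)/\Gamma(a)\asymp_r a^r$ for $a\ge1/2$ and $r\ge0$. So the first factor is $\asymp m^{-p-3/2}$ and the second is $\asymp(k/(k+m))^{p+1/2}$. Hence
$$d_j\lambda_j^2\asymp\lambda^2j^{-1}\tau_j^{p+1/2},\qquad\text{where }\tau_j=\frac{k}{j(j+k)}.\tag{9}$$

**Proposition 6.** *Let $\ell\ge2$ be even, and put $B=\sum_{2\le j\le\ell}j^2d_j|\lambda_j|$. Then*
$$N_p(k,\varepsilon)\lesssim\Big(\frac{k\,\tau_\ell^{p-1/2}}{\varepsilon^2}+\frac{1+B}{\lambda\varepsilon}\Big)\log\ell .$$

*Proof.* Identify functions on $S$ with their $p$-homogeneous extensions, and write $\phi_j$ for the component of $\phi$ of degree $j$. Split
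$$a_x=h_x+b_x,\qquad h_x=\sum_{2\le j\le\ell}\lambda_jZ_j(x,\cdot).$$
Let $H$ be spanned by the harmonics of degrees $2,4,\dots,\ell$, with
$$\|\phi\|_H^2=A^2\sum_j j^2|\lambda_j|^{-1}\|\phi_j\|_2^2 .$$
The number $A$ is chosen below. Note that $\|h_x\|_H=A\sqrt B$. Draw $f$ as in Proposition 5.

*Low degrees.* Let $Y$ be a harmonic form of degree $j$. Its $p$-homogeneous extension is $|y|^{p-j}Y(y)$. For $y,u\in S$, the second derivative of this extension at $y$ in direction $u$ is
$$(p-j)(p-j-2)\langle y,u\rangle^2Y+(p-j)Y+2(p-j)\langle y,u\rangle\partial_uY+\partial_u^2Y .$$
So for $\phi\in H$, the function $\partial_u^2\phi(y)$ on $S\times S$ is an even polynomial of degree at most $\ell+2$ in each variable. By (2), the bound $\|Y\|_\infty\le\sqrt{d_j}\|Y\|_2$ and the Cauchy–Schwarz inequality,
$$\|\phi\|_*\lesssim\sum_jj^2\sqrt{d_j}\,\|\phi_j\|_2\le\frac{\sqrt B}{A}\|\phi\|_H.\tag{10}$$
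By (i) and (10), each $\partial_u^2\Psi(y)$ is subgaussian with parameter $\lesssim\sqrt B/A$. Choose $A=C_p\sqrt{Bk\log\ell}$ with $C_p$ large. Then (3) gives $\|\Psi\|_*<1$ with probability at least $9/10$.

The function $x\mapsto\langle\Psi,h_x\rangle_H$ is an even polynomial of degree at most $\ell$, with $A\sqrt B$-subgaussian values. By (3) and (7), with probability at least $8/10$,
$$\sup_x|f[h_x]|\lesssim A\sqrt{Bk\log\ell}\lesssim Bk\log\ell.\tag{11}$$

*High degrees.* For $b\in\mathcal F$,
$$\|\nabla b\|_2^2=\sum_j\big(p^2+j(j+k-2)\big)\|b_j\|_2^2.\tag{12}$$
Put $s=\tau_\ell^{p/2-1/4}$ and $\alpha=\min\{1,p-2\}$. We claim that for $x,x'\in S$,
$$\|\nabla b_x\|_2\lesssim s\lambda\sqrt k,\qquad\|\nabla(b_x-b_{x'})\|_2\lesssim\lambda\sqrt k\,|x-x'|,\tag{13}$$
$$\|b_x\|_*\lesssim1+B,\qquad\|b_x-b_{x'}\|_*\lesssim|x-x'|^\alpha+\ell B|x-x'|.\tag{14}$$

By (9), (12) and the inequality $\tau_j\le\tau_\ell\,\ell/j$ for $j>\ell$,
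$$\|\nabla b_x\|_2^2\lesssim k\lambda^2\sum_{j>\ell}j^{-1}\tau_j^{p-1/2}\lesssim k\lambda^2s^2 .$$
Also by (12), $\|\nabla(b_x-b_{x'})\|_2\le\|\nabla(e_x-e_{x'})\|_2$. The derivative of $\nabla e_x(y)$ with respect to $x$, in a unit direction $w$, has length $\lesssim|\langle x,y\rangle|^{p-1}+|\langle w,y\rangle|^{p-1}$. Its $L_2(\sigma)$ norm is therefore $\lesssim k^{(1-p)/2}\asymp\lambda\sqrt k$. Integrating along a geodesic proves (13).

For (14), the Hessian of $e_x$ at $y$ is $p(p-1)|\langle x,y\rangle|^{p-2}x\otimes x$. On $S\times S$ it is bounded and $\alpha$-Hölder in $x$. By (10), $\|h_x\|_*\lesssim B$. Finally, $\partial_u^2h_x(y)$ is an even polynomial of degree at most $\ell$ in $x$, so by (2) its Lipschitz constant in $x$ is $\lesssim\ell B$. This proves the claim.

Suppose that $b^1,\dots,b^M\in\mathcal F$ satisfy $\|\nabla b^i\|_2\le v$ and $\|b^i\|_*\le w$. For $0<t\le1/(2w)$, part (ii) gives
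$$\mathbb E\max_i|f[b^i]|\le t^{-1}\log(2M)+2nktv^2.$$
Optimizing over $t$,
$$\mathbb E\max_i|f[b^i]|\le C\big(v\sqrt{nk\log(2M)}+w\log(2M)\big).\tag{15}$$

For $i\ge0$ take a net $\mathcal N_i\subset S$ of mesh $2^{-i}s/\ell$. Since $\tau_\ell\ge1/(2\ell^2)$, we may take $\log|\mathcal N_i|\lesssim(i+1)k\log\ell$. For $i\ge1$, link each $x\in\mathcal N_i$ to a nearest point $x'\in\mathcal N_{i-1}$.

At level $0$, apply (15) to the functions $b_x$ with $x\in\mathcal N_0$. At level $i\ge1$, apply it to the differences $b_x-b_{x'}$ along the links. By (13) and (14), at level $i$ we have $v\lesssim2^{-i}s\lambda\sqrt k$ and $w\lesssim2^{-\alpha i}(1+B)$. The function $x\mapsto f[b_x]$ is continuous, so summing over $i$ gives
$$\mathbb E\sup_x|f[b_x]|\lesssim s\lambda k\sqrt{nk\log\ell}+(1+B)k\log\ell.\tag{16}$$

Combine (11), (iii), and Markov's inequality applied to (16). With positive probability,
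$$\frac{\sup_x|f[a_x]|}{\lambda f[\rho]}\lesssim s\sqrt{\frac{k\log\ell}{n}}+\frac{(1+B)\log\ell}{\lambda n}.$$
The proposition follows from (4). ∎

### Proof of Theorem 2(a)

Put $D_0=\log(1/\varepsilon)/\log k$.

If $D_0\le2p$, then $D$ is bounded, and we take $\ell=2$. Here $B/\lambda=4d_2p/(k+p)\lesssim k$. So Proposition 6 gives (1), which is the assertion in this range.

If $D_0>2p$, take an even $\ell\in[D_0/2,D_0]$. For $j\le\ell$ we have $d_j\le k^\ell\le1/\varepsilon$, and (9) gives $\sqrt{d_j}|\lambda_j|\lesssim\lambda$. Also $1/\lambda\asymp k^{p/2}\le\varepsilon^{-1/2}$. Therefore
$$\frac{1+B}{\lambda\varepsilon}\lesssim\ell^3\varepsilon^{-3/2}\lesssim\varepsilon^{-2}\ell^{1/2-p},$$
where the last step uses $\ell\le\log_2(1/\varepsilon)$. Since $\tau_\ell\le1/\ell$ and $\ell\asymp D$, Proposition 6 gives the assertion. ∎

### Proof of Theorem 2(b)

Let the constants depend also on $k$. Then $d_j\asymp j^{k-2}$ and $\tau_j\asymp j^{-2}$, so (9) gives
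$$|\lambda_j|\asymp_{p,k}j^{-p-k/2}.\tag{17}$$
Hence $B\lesssim(1+\ell^{k/2-p+1})\log\ell$, and Proposition 6 yields
$$N_p(k,\varepsilon)\lesssim\big(\varepsilon^{-2}\ell^{1-2p}+\varepsilon^{-1}+\varepsilon^{-1}\ell^{k/2-p+1}\big)\log^2\ell .$$
Take $\ell\asymp\varepsilon^{-2/(k+2p)}$. The first and third terms in the bracket are then of order $\varepsilon^{-2(k+1)/(k+2p)}$. ∎

## 5. Exactly Euclidean subspaces: proof of Theorem 3

**Lemma 7.** *Let $P$ be a real form of degree $d\ge2$ on $\mathbb R^n$, where $n>k+\binom{k+d-2}{d-1}$. There is a linear isometry $G:\ell_2^k\to\ell_2^n$ such that $|x|^2$ divides $P(Gx)$.*

*Proof.* Consider the space of forms of degree $d$ on $\mathbb R^k$ modulo the multiples of $|x|^2$. Let $\pi$ be the quotient map, and fix any inner product on the quotient. By compactness, some isometry $G$ minimizes $\|\pi(P\circ G)\|^2$. Put $R=P\circ G$.

Choose a unit vector $v$ orthogonal to the range of $G$ such that $(\partial_vP)\circ G=0$. This is possible because these are $k+\binom{k+d-2}{d-1}$ linear conditions on $v$.

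Let $G_i$ be the $i$th column of $G$. Rotating it towards $v$ gives the isometries
$$G_{i,t}\,x=Gx+x_i\big((\cos t-1)G_i+(\sin t)v\big).$$
By the choice of $v$, the expansion in $t$ has no first-order term:
$$P(G_{i,t}\,x)=R(x)+\frac{t^2}2\Big(x_i^2\,(\partial_v^2P)(Gx)-x_i\,\partial_iR(x)\Big)+O(t^3).$$
By minimality, for each $i$,
$$\big\langle\pi R,\ \pi\big(x_i^2\,(\partial_v^2P)\circ G-x_i\,\partial_iR\big)\big\rangle\ge0 .$$
Sum over $i$. The first terms add up to a multiple of $|x|^2$, which $\pi$ annihilates. By Euler's identity, $\sum_i x_i\partial_iR=d\cdot R$. Thus $-d\|\pi R\|^2\ge0$, so $\pi R=0$. ∎

Define $n_2(k)=2k-1$ and, for even $d\ge4$,
$$n_d(k)=1+n_{d-2}(k)+\binom{n_{d-2}(k)+d-2}{d-1}.$$
Then $n_4(k)=2k+\binom{2k+1}3$ and $n_d(k)\le C_dk^{(d-1)!!}$.

**Corollary 8** (a polynomial bound in the Gromov–Milman conjecture). *Let $d$ be even and $n\ge n_d(k)$. Every real form of degree $d$ on $\mathbb R^n$ is a constant multiple of $|x|^d$ on some $k$-dimensional subspace.*

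*Proof.* For $d=2$ this is classical. Subtract the median eigenvalue times $|x|^2$. Pair the eigenvectors on the two sides of the median, and choose a nonzero null vector in each of the resulting $k-1$ planes. These vectors and the median eigenvector span the required subspace.

For $d\ge4$, Lemma 7 gives a subspace of dimension $n_{d-2}(k)$ on which the form equals $|x|^2Q(x)$. Apply the induction hypothesis to $Q$. ∎

If $p$ is even and $X\subset L_p$, then $\|x\|^p$ is a form of degree $p$ on $X$. Corollary 8, applied with any Euclidean structure on $X$, gives the upper bounds in Theorem 3.

The lower bound is a dimension count. Let $\mathcal P$ be the space of forms of degree $p$ on $\mathbb R^n$, where $n\ge k$. The $p$th powers of linear forms span $\mathcal P$, so their finite sums form a cone with nonempty interior. An interior point $P$ is positive definite, so $P^{1/p}$ is the norm of an $n$-dimensional subspace of $L_p$.

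Consider the triples $(E,q,P)$ in which $E$ is a $k$-dimensional subspace, $q$ is a positive definite quadratic form on $E$, and $P\in\mathcal P$ satisfies $P|_E=q^{p/2}$. They form a smooth manifold of dimension
$$k(n-k)+\binom{k+1}2+\dim\mathcal P-\binom{k+p-1}p\le\dim\mathcal P+nk-\binom{k+p-1}p .$$
If $nk<\binom{k+p-1}p$, its projection to $\mathcal P$ has measure zero, so it misses some interior point of the cone. Hence
$$N_p(k,0)\ge \frac1k\binom{k+p-1}p\ge \frac{k^{p-1}}{p!}.\qquad∎$$

## 6. Lower bounds: proof of Theorem 4

After scaling, the embedding gives vectors $u_i\in S$ and weights $w_i\ge0$ with $\sum_i w_i=1/\lambda$ such that
$$F(x)=\sum_{i=1}^nw_i|\langle u_i,x\rangle|^p\quad\text{satisfies}\quad\big|F(x)-|x|^p\big|\lesssim\varepsilon|x|^p .$$

### Part (a)

Let $\nu=\lambda\sum_i w_i\delta_{u_i}$, a probability measure, and put $\nu_j=\int Z_j(u,\cdot)\,d\nu(u)$. Then $F=\sum_j(\lambda_j/\lambda)\nu_j$ on $S$, so
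$$\sum_{j\ge2}(\lambda_j/\lambda)^2\|\nu_j\|_2^2\lesssim\varepsilon^2.$$
Choose an even $\ell\asymp_kn^{1/(k-1)}$ such that $M=\sum_{j\le\ell}d_j\ge2n$. The kernel
$$\Big(\sum_{j\le\ell}Z_j\Big)^2=\sum_{j\le2\ell}c_jZ_j$$
is nonnegative and equals $M^2$ on the diagonal. Nonnegativity gives $|c_j|\le c_0=M$. Integrating against $\nu\otimes\nu$,
$$2M\le M^2/n\le M+M\sum_{2\le j\le2\ell}\|\nu_j\|_2^2 .$$
So the last sum is at least $1$. By (17), $\varepsilon\gtrsim_{p,k}\ell^{-p-k/2}$, which proves (a). ∎

### Part (b)

We construct a bounded operator that almost annihilates $|x|^p$, but under which the terms of $F$ cannot cancel.

**A signed measure.** Let $m=\lceil p+2L\rceil$ and $a=1/1600$. Then $m\asymp L$ and $2^{-m}\le\varepsilon$. Let $t_0,\dots,t_m$ be the extremal points of the degree-$m$ Chebyshev polynomial $T_m$, transplanted to $[a/m^2,a]$.

Lagrange interpolation gives coefficients $c_i$ with $Q(0)=\sum_i c_iQ(t_i)$ whenever $\deg Q\le m$. Their signs alternate, so
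$$\sum_i|c_i|=T_m\Big(\frac{m^2+1}{m^2-1}\Big)\le\Big(\frac{m+1}{m-1}\Big)^m\le9 .$$
Let $\kappa$ be the convolution square of $\delta_0-\sum_i c_i\delta_{t_i}$. It is supported in $[0,1/800]$, has total variation at most $100$, and annihilates polynomials of degree at most $m$. Its Laplace transform $\hat\kappa(s)=(1-\sum_i c_ie^{-st_i})^2$ satisfies
$$\hat\kappa\ge0,\qquad\hat\kappa(s)\ge\tfrac14\quad\text{for }s\ge4800m^2.\tag{18}$$

**The operator.** Let $\xi$ be a centred Gaussian vector in $\mathbb R^k$ with $\mathbb E|\xi|^2\le k$ and $\mathbb P(|\xi|>2\sqrt k)\le2\varepsilon^2$. Define
$$\mathcal AF(x)=\int\mathbb E\,F(x+\sqrt t\,\xi)\,d\kappa(t).$$
We claim that
$$|\mathcal AF(x)|\lesssim\big(\varepsilon+\mathbf 1_{\{|x|<\sqrt k/10\}}\big)\,(|x|+\sqrt k)^p.\tag{19}$$
This is immediate when $|x|<\sqrt k/10$. Otherwise, replace $F$ by $|\cdot|^p$ and discard the event $|\xi|>2\sqrt k$. By the Cauchy–Schwarz inequality, the total error is $\lesssim\varepsilon(|x|+\sqrt k)^p$.

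On the remaining event, the roots of $|x|^2+2z\langle x,\xi\rangle+z^2|\xi|^2$ have modulus $|x|/|\xi|\ge1/20$. So its $(p/2)$th power is holomorphic in $|z|<1/20$, and it is bounded there by $(2|x|)^p$. Since $\xi$ is symmetric, only the even part of this function contributes. That part is holomorphic in $t=z^2$ for $|t|<1/400$. On $[0,1/800]$ it is within $2^{-m}(2|x|)^p$ of its Taylor polynomial of degree $m$, which $\kappa$ annihilates. This proves (19).

**The term $k^{p/2}/\varepsilon$.** Let $w_1$ be the largest weight, so $w_1\ge1/(\lambda n)$. Let $\zeta$ be a standard Gaussian variable and take $\xi=\sqrt{k/m}\,\zeta u_1$. Let $g'$ be a standard Gaussian vector in $u_1^\perp$. Since $k\ge C_pL$, we have $\mathbb P(|g'|<\sqrt k/10)\le\varepsilon$. So (19) gives $|\mathbb E\,\mathcal AF(g')|\lesssim\varepsilon k^{p/2}$.

Put $\alpha_i=1-\langle u_i,u_1\rangle^2$ and $\beta_i=(k/m)\langle u_i,u_1\rangle^2$. Then
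$$\mathbb E\,\mathcal AF(g')=\mathbb E|\zeta|^p\sum_iw_i\int(\alpha_i+\beta_it)^{p/2}\,d\kappa(t).$$
Since $p/2$ is not an integer, for $r\ge0$ we have
$$r^{p/2}=\frac1{\Gamma(-p/2)}\int_0^\infty\Big(e^{-sr}-\sum_{0\le l<p/2}\frac{(-sr)^l}{l!}\Big)\frac{ds}{s^{1+p/2}}.$$
The measure $\kappa$ annihilates the polynomial part, so
$$\mathbb E\,\mathcal AF(g')=\frac{\mathbb E|\zeta|^p}{\Gamma(-p/2)}\sum_iw_i\int_0^\infty e^{-s\alpha_i}\,\hat\kappa(s\beta_i)\,\frac{ds}{s^{1+p/2}}.$$
By (18), all these integrals are nonnegative. The one with $i=1$ has $\alpha_1=0$ and is $\gtrsim(k/m)^{p/2}m^{-p}$. Hence $w_1\lesssim\varepsilon m^{3p/2}$, which gives $n\gtrsim k^{p/2}\varepsilon^{-1}L^{-3p/2}$.

**The term $k/\varepsilon^2$.** Now let $\xi$ be a standard Gaussian vector in $\mathbb R^k$. It is admissible because $k\ge C_pL$. There is a constant $\gamma_p\ne0$ such that
$$|r|^p=\gamma_p\int_0^\infty\Big(\cos(sr)-\sum_{0\le l<p/2}\frac{(-1)^l(sr)^{2l}}{(2l)!}\Big)\frac{ds}{s^{1+p}}.$$
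Indeed, the integral converges, is $p$-homogeneous in $r$, and has an integrand of constant sign. Again $\kappa$ annihilates the polynomial part, so
$$\mathcal AF(x)=\gamma_p\sum_iw_i\psi(\langle u_i,x\rangle),\qquad\psi(r)=\int_0^\infty\cos(sr)\,\hat\kappa(s^2/2)\,\frac{ds}{s^{1+p}}.$$
The last integral converges absolutely, because $\hat\kappa$ is bounded and vanishes to order greater than $m$ at $0$. By (18), $\psi$ is positive definite, and
$$\mathbb E|\psi(\zeta)|\ge\mathbb E\big[\psi(\zeta)\cos(100m\zeta)\big]\ge\frac12\int_0^\infty e^{-(s-100m)^2/2}\,\hat\kappa(s^2/2)\,\frac{ds}{s^{1+p}}\gtrsim m^{-1-p}.$$

Let $g$ be a standard Gaussian vector in $\mathbb R^k$, and let $q$ be an even integer with $k/(2L)\le q\le k/L$. Since $\mathbb P(|g|<\sqrt k/10)\le e^{-k}\le\varepsilon^q$, estimate (19) gives
$$\|\mathcal AF(g)\|_{L_q}\lesssim\varepsilon k^{p/2}.$$

Put $\psi_i=\psi(\langle u_i,g\rangle)$, and let $r_i$ be independent random signs, independent of $g$. A product of positive definite functions is positive definite, so it has nonnegative Gaussian mean. Thus every product of the $\psi_i$ has nonnegative expectation. Expanding the $q$th power gives the first inequality below:
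$$\Big\|\sum_iw_i\psi_i\Big\|_{L_q}\ge\Big\|\sum_ir_iw_i\psi_i\Big\|_{L_q}\ge\mathbb E|\psi(\zeta)|\,\Big\|\sum_ir_iw_i\Big\|_{L_q}\ge\frac{\mathbb E|\psi(\zeta)|}{\lambda n}\Big\|\sum_ir_i\Big\|_{L_q}.$$
The second is Jensen's inequality, after absorbing the sign of $\psi_i$ into $r_i$. The third follows by averaging over permutations of the weights.

Since $q\le2k\le2n$, we have $\|\sum_i r_i\|_{L_q}\ge c\sqrt{qn}$. Altogether $\varepsilon\gtrsim m^{-1-p}\sqrt{q/n}$, that is, $n\gtrsim k\varepsilon^{-2}L^{-2p-3}$. ∎
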